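# Periodic solutions of resonant Klein–Gordon equations on $\mathbb S^3$ for most frequencies and every power

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer power $p\ge2$ we construct arbitrarily many small smooth time-periodic solutions of the completely resonant Klein–Gordon equation on $\mathbb S^3$, for a set of frequencies of asymptotically full measure. The result covers Hopf plane waves of all momenta, and spherically symmetric solutions for $2\le p\le5$. No nondegeneracy of the resonant system is needed. The Nash–Moser iteration is replaced by an induction on Conley indices, based on the Smith inequality.

## 1. Introduction

Let $A=1-\Delta_{\mathbb S^3}$ and let $p\ge2$ be an integer. We study

$$-\partial_t^2\phi-A\phi=\begin{cases}|\phi|^{p-1}\phi,&p\text{ odd},\\ \phi^p,&p\text{ even},\end{cases}\tag{1}$$

in two symmetry classes. In both, the *profile* $u(t,\vartheta)$, $0\le\vartheta\le\pi$, is real.

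* **(S) Spherical symmetry.** Here $2\le p\le5$ and $\phi=u(t,\vartheta)$, where $\vartheta$ is the distance to a pole.
* **(H) Hopf plane waves.** Here $\phi=u(t,\vartheta)e^{i\mu_1\xi_1+i\mu_2\xi_2}$ at the point $(e^{i\xi_1}\sin\frac\vartheta2,e^{i\xi_2}\cos\frac\vartheta2)$. Either $p$ is odd and $\mu\in\mathbb Z^2$ is arbitrary, or $p$ is even and $\mu=0$.

### Previous results

The set
$$\Omega_\gamma=\{\omega\in[\tfrac12,2]:|\omega\ell-j|\ge\gamma/\ell\ \text{ for all }\ell\ge1,\ j\ge0,\ j\ne\ell\}$$
has measure zero. For frequencies $\omega\in\Omega_\gamma$ near $1$, Chatzikaleas and Smulevici [CS] found periodic solutions for $p=3$, in class (S) and in class (H) for certain momenta. Berti, Langella and Silimbani [BLS] treated $p=2,5$ in class (S), and $p=3$ in class (H) for all momenta, for the same frequencies.

Silimbani [Si] obtained a frequency set of asymptotically full measure for $p=3$ in class (S). He uses explicit nondegenerate solutions of the resonant system, and leaves the Hopf case open. Ficek and Maliborski [FM] gave a computer-assisted construction of large cubic solutions with frequency $23/8$.

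For the resonant string, Berti and Bolle obtained asymptotically full measure under a nondegeneracy condition [BB1], and without it for generic families of nonlinearities [BB2].

### The result

Put $(\varsigma,q)=(1,p+1)$ for odd $p$, and $(\varsigma,q)=(-1,2p)$ for even $p$. Write $\omega=\sqrt{1+\varsigma\varepsilon}$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Theorem 1.** *Fix any of the cases (S), (H). There are integers $m_1<m_2<\cdots$, nonempty compact sets $\mathcal K_i\subset C^\infty(\mathbb T\times\mathbb S^3)$ of solutions of $\partial_t^2v+Av=0$ with minimal period $2\pi/m_i$, and sets $\mathcal E_i\subset(0,\frac12)$, with the following properties.*

1. *$|(0,\delta)\setminus\mathcal E_i|\le C_i\delta^{9/8}$ for $0<\delta<\frac12$.*
2. *For each $\gamma>0$, every sufficiently small $\varepsilon$ with $\omega\in\Omega_\gamma$ belongs to $\mathcal E_i$.*
3. *For $\varepsilon\in\mathcal E_i$, equation (1) has a $C^\infty$ solution in the given class, even in time, with minimal period $2\pi/(m_i\omega)$, of the form*
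$$\phi(t,\cdot)=\varepsilon^{1/(q-2)}u_{i,\varepsilon}(\omega t,\cdot).$$
*For every $s$, $\operatorname{dist}_{C^s}(u_{i,\varepsilon},\mathcal K_i)\to0$ as $\varepsilon\to0$ in $\mathcal E_i$.*

Intersecting $\mathcal E_1,\dots,\mathcal E_n$ gives $n$ geometrically distinct solutions for a set of frequencies of one-sided density one at $\omega=1$. The theorem contains both main theorems of [BLS]. The following is new.

* **Frequencies.** In every case of [BLS], the null set is enlarged to a set of asymptotically full measure. This includes the Hopf case left open in [Si].
* **Powers.** Every $p\ge2$ is covered in class (H), with real solutions when $\mu=0$. In class (S) we also cover $p=4$, which [BLS] regarded as supercritical.

We do not treat class (S) for $p\ge6$. Unlike [Si], we claim neither analyticity in time nor regular dependence on $\varepsilon$.

### Method

We eliminate only the modes with large divisors. The remaining modes form sparse clusters, which we add one at a time. The functional is almost even in each new cluster $h$. The Smith inequality therefore preserves a nontrivial Conley index, provided there is no approximate critical point on some sphere $\|h\|=r$. Such a point would give a resonant critical point of a functional perturbed by $r^2$ times the mean of the potential. A Sard estimate excludes this for most $(r,\omega)$.

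The splitting of the kernel follows [BB1, BLS]. The radius $r$ plays a role similar to that of the generic parameters in [BB2]. The semialgebraic arguments adapt ideas of Yomdin [Y] and Bourgain [Bo]. The Smith inequality was applied to Conley indices, for a different purpose, in [LM].

## 2. The resonant problem

### Spaces

All measures on $\mathbb T$ and $\mathbb S^3$ are normalized. In each class $A$ has simple eigenvalues $j^2$, $j\in\mathcal J$, with normalized eigenfunctions $e_j$.

In (S), $\mathcal J=\{1,2,\dots\}$ and $e_j=\sin j\vartheta/\sin\vartheta$.

In (H), $\mathcal J=\{2n+1+|\mu_1|+|\mu_2|:n\ge0\}$, and the profile of $e_j$ is a multiple of
$$\sin^{|\mu_1|}\tfrac\vartheta2\,\cos^{|\mu_2|}\tfrac\vartheta2\;P_n^{(|\mu_1|,|\mu_2|)}(\cos\vartheta).$$
Here $|e_j|\le\sqrt j$, because $e_j/\sqrt j$ is a matrix coefficient of the $j$-dimensional irreducible unitary representation of $SU(2)$.

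In both classes, for $b\in C^1[0,\pi]$,
$$\int_{\mathbb S^3}b\,|e_j|^2=\frac1\pi\int_0^\pi b\,d\vartheta+O(j^{-1/2}\|b\|_{C^1}).\tag{2}$$
This is immediate in (S). In (H), by [Sz, Theorem 8.21.13], the density of $|e_j|^2$ with respect to $d\vartheta$ is $\frac2\pi\cos^2(j\vartheta/2+\text{const})+O(1/(j\sin\vartheta))$ on $[1/j,\pi-1/j]$. Since the total mass is one, the end intervals carry mass $O(j^{-1/2})$, and (2) follows.

Fix $m\ge1$ having a multiple in $\mathcal J$. Every odd $m$ qualifies. A *mode* is a pair $k=(\ell,j)$ with $\ell\in m\mathbb N$, $j\in\mathcal J$, where $0\in\mathbb N$. Let $\varphi_k$ be $\cos(\ell t)e_j$, normalized in $L^2$, and let $|\cdot|$ be the $\ell^1$ norm on pairs. For $u=\sum u_k\varphi_k$ put
$$\|u\|_{s,\sigma}^2=\sum|k|^{2s}e^{2\sigma\ell}|u_k|^2,\qquad \|u\|_s=\|u\|_{s,0},\qquad\langle u,u'\rangle=\sum u_ku_k'.$$
Let $X^s$ be the space with norm $\|\cdot\|_s$, which is equivalent to the $H^s(\mathbb T\times\mathbb S^3)$ norm. We allow complex coefficients when discussing holomorphy.

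Products always mean products of profiles. For $\mu\ne0$, a product of $p$ profiles corresponds to an ordinary product in which $(p-1)/2$ factors are composed with the isometry $\xi\mapsto-\xi$. Thus the usual product estimates apply. For $s>2$, the $p$-fold product is bounded in $\|\cdot\|_{s,\sigma}$ uniformly in $\sigma\ge0$, as one sees by translating $t$ to $t+i\sigma$.

Let $V$ be spanned by the modes with $\ell=j$, and $W$ by the others. Write $\Pi_V,\Pi_W$ for the projections and $V^s=V\cap X^s$. For even $p$, every $v\in V$ satisfies $v(t+\pi,-z)=-v(t,z)$. Hence $v^p$ contains only modes with $\ell-j$ odd, and in particular
$$\Pi_Vv^p=0\qquad(p\text{ even}).\tag{3}$$

### Ground states

Define $K\varphi_k=(j^2-\ell^2)^{-1}\varphi_k$ on $W$, and $K=0$ on $V$. Set
$$g(v)=\begin{cases}v^p,&p\text{ odd},\\ p\,v^{p-1}K(v^p),&p\text{ even},\end{cases}\qquad \mathcal G(v)=\tfrac1q\langle g(v),v\rangle,\qquad J(v)=\tfrac12\langle Av,v\rangle-\mathcal G(v).$$
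Critical points of $J$ on $V$ solve $Av=\Pi_Vg(v)$.

**Lemma 2.** *$J$ attains its minimum $c$ on $\{v\in V^1\setminus\{0\}:J'(v)v=0\}$. The set $\mathcal K$ of minimizers consists of critical points and is compact in $C^\infty$.*

*Proof.* Suppose first that $v\in V$ involves only $\Lambda\le j<2\Lambda$, and let $4\le\rho<\infty$.

In (H), $\|v\|_{L^\infty}\le C\Lambda\|v\|_0$, so $\|v\|_{L^\rho}\le C\Lambda^{1-2/\rho}\|v\|_0$. In (S), Bernstein's inequality in time gives
$$\|v(\cdot,\vartheta)\|_{L^\rho(\mathbb T)}\le C\Lambda^{1/2-1/\rho}\min(\Lambda,1/\sin\vartheta)\|v\|_0,$$
so $\|v\|_{L^\rho}\le C\Lambda^{3/2-4/\rho}\|v\|_0$. Therefore $V^s$ embeds compactly in $L^\rho$ if
$$s>1-2/\rho\ \text{ in (H)},\qquad s>3/2-4/\rho\ \text{ in (S)}.\tag{4}$$

Since $|j^2-\ell^2|\ge|k|$ on $W$, the operator $K$ gains one derivative. By Sobolev embedding in dimension four, it maps $L^\rho$ to $L^{\rho^*}$, where $1/\rho^*=1/\rho-1/4$ and $4/3\le\rho\le2$.

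By Hölder's inequality, $g$ is a bounded polynomial map $L^{4p}\to L^2$. For $p\le5$ it is also bounded $L^7\to L^{4/3}$. For $p=4$ the count of exponents is $\frac37+\frac47-\frac14=\frac34$. By (4), $\mathcal G$ is smooth and weakly continuous on bounded subsets of $V^1$.

For odd $p$, $\mathcal G$ is clearly positive. For even $p$, let $\mathcal M_s$ denote the mean over spheres of geodesic radius $s$. It multiplies $e_j$ by $\sin js/(j\sin s)$. On modes with $\ell-j$ odd, direct integration gives
$$KF(t)=\frac12\int_0^\pi\sin s\;\mathcal M_sF(t-s)\,ds.$$
Thus $\mathcal G(v)=\frac12\langle v^p,Kv^p\rangle>0$ for continuous $v\ne0$.

It follows that $\mathcal G$ attains a positive maximum on $\langle Av,v\rangle\le1$. By homogeneity, $\mathcal K$ is a fixed multiple of the set of maximizers, and consists of critical points.

Let $v\in\mathcal K$. In (S), $g(v)\in L^{4/3}$, so the dual of (4) and the equation give $v\in V^s$ for all $s<3/2$. In both classes we therefore have $v\in L^{4p}$, and then $v\in V^2$. If $v\in V^s$ with $s\ge2$, then $v\in L^\infty_tH^s(\mathbb S^3)$. Hence $g(v)\in L^2_tH^s(\mathbb S^3)$ and $v\in V^{s+2}$. All these bounds are uniform on $\mathcal K$. ∎

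**Choice of $m$.** If $v\in V$ has period $2\pi/m'$, then $\|v\|_0\le\|v\|_1/m'$. So there is a largest $m'$ for which some element of $\mathcal K$ has period $2\pi/m'$. Replacing $m$ by $m'$ leaves $c$ unchanged and replaces $\mathcal K$ by a subset. We may therefore assume that all elements of $\mathcal K$ have minimal period $2\pi/m$. There are arbitrarily large such $m$, and these are the $m_i$. We fix one.

Every $u\in X^4$ close enough to $\mathcal K$ also has minimal period $2\pi/m$. Otherwise, by compactness, some element of $\mathcal K$ would have a smaller period or be independent of time.

**A finite-dimensional model.** Fix $R$ with $\|v\|_4\le R-2$ on $\mathcal K$. Let $E_0\subset V$ be spanned by the modes with $j\le N$, and let $P_0$ be the projection onto it. For large $N$ and $x\in E_0$ with $\|x\|_4<12R$, the map
$$y\mapsto A^{-1}(\Pi_V-P_0)g(x+y)\tag{5}$$
is a contraction of the unit ball of $V^4$. Call its fixed point $y_0(x)$, and put $J_0(x)=J(x+y_0(x))$. This function is real analytic. For large $N$, each $v\in\mathcal K$ equals $P_0v+y_0(P_0v)$. We fix $N$ large enough for this and for Lemma 4 below.

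## 3. Arithmetic of the frequency

From now on $\varepsilon\in I=[\delta,2\delta]$, with $\delta$ sufficiently small. Logarithms are to base 2. Put
$$\kappa=\delta^{1/4},\qquad L_0=2^{\lceil\delta^{-1/8}\rceil},\qquad\alpha=200c_0,\qquad\beta=\frac1{50c_0},$$
where $c_0\ge1$ is the absolute integer in Lemma 7. A *scale* is a power of two $L\ge L_0$. Note that $\delta^{-1}\le(\log L)^8$. Constants $C$ do not depend on $\delta$, $\varepsilon$ or $L$.

Let $\theta_k=\omega^2\ell^2-j^2$. Call a pair $k=(\ell,j)\in\mathbb N^2$ *resonant* if $\ell\ne j$ and $|\theta_k|\le\kappa$. Such a pair satisfies $|\omega\ell-j|\le\kappa/\ell$. Hence two nonproportional resonant pairs with $\ell'\le\ell$ satisfy
$$1\le|j\ell'-j'\ell|\le2\kappa\ell/\ell'.\tag{6}$$

**Lemma 3.** *Outside a subset of $I$ of measure $O(\delta^{9/8})$, the following hold for every scale $L$, with $\tau=(\log L)^{-20}$.*

* **(A1)** *No resonant pair has $\ell<L_0$.*
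* **(A2)** *$|\theta_k|\ge\tau$ for all $k\ne0$ with $\ell\le L^2$. At most $(\log L)^{21}$ resonant pairs have $\ell\le L^2$.*
* **(A3)** *Nonproportional resonant pairs with $\ell,\ell'\le L^2$ satisfy $|\theta_k-\theta_{k'}|\ge\tau$.*
* **(A4)** *There is an integer $a\in[N,2^{(\log L)^\beta}]$ such that no resonant pair has $a<\ell\le a'$, where $a'=a(\log L)^{\alpha+1}$.*

*Proof.* We use $|\partial_\varepsilon\theta_k|=\ell^2$. A resonant pair has $1\le|j-\ell|\le C\delta\ell$. So (A1) fails on a set of measure at most $C\delta\kappa\log L_0\le C\delta^{9/8}$.

For each other condition we bound the exceptional measure at scale $L$ by $C(\log L)^{-18}$. These bounds sum to $O(\delta^2)$.

For each $\ell$, only $O(\ell)$ values of $j$ matter. Summing interval lengths proves the first part of (A2). The number of resonant pairs with $\ell\le L^2$ has integral $O(\log L)$ over $I$, so Markov's inequality proves the second part.

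For (A3), fix $k'$ and a dyadic $\Lambda\ge\ell'$, and let $d=\gcd(\ell',j')$. For $\Lambda\le\ell<2\Lambda$, the determinant in (6) takes at most $2\Lambda/(d\ell')$ values. Each value occurs for at most $2d\Lambda/\ell'$ pairs $k$. Each pair excludes an interval of length $C\tau/\Lambda^2$. Summing $C\tau/\ell'^2$ over $k'$ and $\Lambda$ gives $C\tau(\log L)^2$.

For (A4), take $\omega$ irrational, with partial quotients $\mathsf a_i$ and convergents $\mathsf p_i/\mathsf q_i$. By Legendre's theorem a resonant pair equals $d(\mathsf q_i,\mathsf p_i)$ for some $d,i$. Since $|\omega\mathsf q_i-\mathsf p_i|>1/(2\mathsf q_{i+1})$, we have $d^2\mathsf q_i<2\kappa\mathsf q_{i+1}$. Therefore
$$\mathsf q_i\le\ell<\mathsf q_{i+1},\qquad\mathsf a_{i+1}\ge1/(3\kappa).$$
Conditionally on the preceding quotients, the last inequality has Lebesgue probability at most $6\kappa$.

Put $n=\lfloor(\log L)^{\beta/2}\rfloor$ and $h=2\lceil(\alpha+1)\log\log L\rceil+2$. Consider $\lfloor n/h\rfloor$ disjoint strings of $h$ consecutive indices in $(n,2n]$. Each string has all its quotients below $1/(3\kappa)$ with conditional probability at least $(1-6\kappa)^h\ge(\log L)^{-\beta/8}$. Outside a set of measure $C\exp(-(\log L)^{\beta/4})$, some string $i+1,\dots,i+h$ has this property.

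Take $a=\mathsf q_i\ge N$. No resonant $\ell$ lies in $[\mathsf q_i,\mathsf q_{i+h})$, and $\mathsf q_{i+h}\ge2^{h/2}a>a'$. Finally, (A2) applied to the convergents gives $\mathsf q_{l+1}\le(\log L)^{21}\mathsf q_l$ as long as $\mathsf q_l\le L^2$. Hence $a\le(\log L)^{42n}\le2^{(\log L)^\beta}$. ∎

We record one consequence:
$$k\text{ resonant},\quad0<|k'-k|\le\ell^{1/4}\quad\Longrightarrow\quad|\theta_{k'}|\ge\ell^{1/2}.\tag{7}$$
Indeed, apply (A2), with $L\le\ell<2L$, to $(|\ell'-\ell|,|j'-j|)$. It gives $|\omega\ell'-j'|\ge\frac12\tau\ell^{-1/4}-1/\ell$, while $\omega\ell'+j'\ge\ell$.

## 4. Reduction to the resonant modes

Put $\nu=\varepsilon$ for odd $p$ and $\nu=\sqrt\varepsilon$ for even $p$. The substitution $\phi(t)=\varepsilon^{1/(q-2)}u(\omega t)$ turns (1) into
$$\Theta u=\nu u^p,\qquad\Theta\varphi_k=\theta_k\varphi_k.\tag{8}$$
Its functional is $\Psi(u)=\frac12\langle\Theta u,u\rangle-\frac\nu{p+1}\langle u^p,u\rangle$.

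Let $E\subset X^4$ be the closed span of $E_0$ and the resonant modes, with projection $P$. Let $T=\Theta^{-1}(1-P)$, with eigenvalues $t_k$. If $\ell\ne j$ and $\ell\le1/(4\delta)$, then $|\theta_k|\ge|k|/2$. Therefore
$$|t_k|\le\frac{2}{\delta N|k|}\quad(\ell=j),\qquad|t_k|\le2\min(\kappa^{-1},|k|)\quad(\ell\ne j).\tag{9}$$

Lemmas 4 and 5 use only (A1).

**Lemma 4.** *Let $\sigma\ge0$ and let $x\in E$ be complex, with $\|x\|_{4,\sigma}<12R$. Then $y\mapsto\nu T(x+y)^p$ is a $\frac12$-contraction of the unit ball of the norm*
$$[y]_\sigma=\|y\|_{4,\sigma}+(N\delta)^{-1/2}\|\Pi_Wy\|_{3,\sigma}.$$
*This remains true if $\nu$ and the $t_k$ are replaced by complex numbers of at most twice their modulus.*

*Proof.* By (A1), $\|\Pi_Wx\|_{3,\sigma}\le12R/L_0$, so $[x]_\sigma\le12R+1$. Suppose $[u]_\sigma\le12R+3$. In this proof, constants are independent of $N$ and $\sigma$.

We have $\|u^p\|_{4,\sigma}\le C$ and $|\nu|\,\|\Pi_Vu^p\|_{3,\sigma}\le C\delta\sqrt N$. For even $p$, the second bound follows from (3), since each surviving term contains a factor $\Pi_Wu$. By (9),
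$$\|\nu T\Pi_Vu^p\|_{4,\sigma}\le\frac C{\sqrt N},\qquad\|\nu T\Pi_Wu^p\|_{4,\sigma}\le\frac{C\sqrt\delta}\kappa,\qquad\|\nu T\Pi_Wu^p\|_{3,\sigma}\le C\sqrt\delta.$$
Thus $[\nu Tu^p]_\sigma\le C(N^{-1/2}+\delta^{1/4})$. Cauchy's estimate gives the same bound for the derivative on $[u]_\sigma\le12R+2$. ∎

Let $y(x)$ be the fixed point. By uniqueness it does not depend on $\sigma$. Define
$$u(x)=x+y(x),\qquad\Phi(x)=\Psi(u(x)),\qquad M(x)=\frac1{2\pi^2}\int_0^{2\pi}\!\!\int_0^\pi p\nu\,u(x)^{p-1}\,d\vartheta\,dt.$$
Gradients $\nabla$ refer to $\langle\cdot,\cdot\rangle$. We have $\nabla\Phi(x)=\Theta x-\nu Pu(x)^p$, so real critical points of $\Phi$ give solutions of (8).

The maps $u$ (into $X^4$), $\Phi$, $M$ and $\nabla\Phi$ (into $X^0$) are holomorphic and uniformly bounded on $\|x\|_4<12R$, and $|M|\le\frac12$. Their derivatives are therefore uniformly bounded on smaller balls.

Let $\Pi_{\ge\Lambda}$ project onto time frequencies $\ell\ge\Lambda$. Lemma 4 gives
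$$\|x\|_{4,\sigma}<12R\quad\Longrightarrow\quad\|\Pi_{\ge\Lambda}u(x)\|_4+\|\Pi_{\ge\Lambda}u(x)^p\|_4\le Ce^{-\sigma\Lambda}.\tag{10}$$
If $\|x\|_4\le4R$ and $x$ has time frequencies at most $a$, this applies with $\sigma=1/a$.

**Lemma 5.** *As $\delta\to0$, we have $u(x)\to x+y_0(x)$ in $X^4$ and $\varepsilon^{-1}\Phi|_{E_0}\to\varsigma J_0$ in $C^1$, uniformly for $x\in E_0$ with $\|x\|_4\le R$.*

*Proof.* Write $u(x)=v+w\in V\oplus W$. We saw that $\|w\|_4\le C\delta^{1/4}$. We claim that
$$\varsigma\varepsilon^{-1}\nu\,\Pi_Vu^p=\Pi_Vg(v)+o(1)\quad\text{in }X^3.\tag{11}$$
This is clear for odd $p$.

For even $p$, note that $T\Pi_W\to-K$ in operator norm from $X^4$ to $X^3$. Indeed, each eigenvalue converges, and $|t_k|/|k|\le\max(2|k|^{-2},4\delta/\kappa)$ on $W$. Hence $w/\nu=-Kv^p+o(1)$ in $X^3$. Expanding $(v+w)^p$ and using (3) gives (11).

By (11), $\Pi_Vy(x)$ is a fixed point of (5) up to $o(1)$ in $X^4$. This proves the first assertion. It then follows from (11) that $\varsigma\varepsilon^{-1}P_0\nabla\Phi\to\nabla J_0$. Both functions vanish at $0$. ∎

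From now on assume (A1)–(A4).

**Lemma 6.** *Let $x\in E$ be complex with $\|x\|_4\le4R$, and let $\Lambda$ be a scale. If $h$ is a combination of resonant modes with $\ell\ge\Lambda$, then*
$$\|\Phi''(x)h-(\Theta-M(x))h\|_0\le\Lambda^{-1/5}\|h\|_0.$$

*Proof.* The function $b=p\nu u(x)^{p-1}$ is bounded in $H^4(\mathbb T\times\mathbb S^3)\subset C^1$. Differentiating the fixed point equation gives
$$\Phi''(x)=P(\Theta-b-b\mathsf Gb)P,\qquad\mathsf G=\sum_{i\ge0}(Tb)^iT=(1+\mathsf Gb)T.$$
By Lemma 4 and $\|T\|\le C/\delta$, the norm of $\mathsf G$ on $X^4$ is at most $C\delta^{-2}$. Since $\mathsf G$ is symmetric for $\langle\cdot,\cdot\rangle$, the same bound holds on $X^{-4}$, and by interpolation on $X^0$.

Let $k$ be a resonant mode. The Leibniz rule and $|e_j|\le j$ give
$$\|(A-j^2)(b\varphi_k)\|_0+\|(\partial_t^2+\ell^2)(b\varphi_k)\|_0\le C\ell.$$
Hence $\sum_{k'}|k'-k|^2|(b\varphi_k)_{k'}|^2\le C$. So the part of $b\varphi_k$ with $|k'-k|>\ell^{1/4}$ has norm $O(\ell^{-1/4})$.

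By (7), $\|Tb\varphi_k\|_0\le C\delta^{-1}\ell^{-1/4}$, and therefore $\|b\mathsf Gb\varphi_k\|_0\le C\delta^{-3}\ell^{-1/4}$. By (7) and (2), in $X^0$,
$$Pb\varphi_k=\langle b\varphi_k,\varphi_k\rangle\varphi_k+O(\ell^{-1/4})=M(x)\varphi_k+O(\ell^{-1/4}).$$
Thus the error on $\varphi_k$ is at most $C(\log\ell)^{24}\ell^{-1/4}$. By the count in (A2), its sum over resonant modes with $\ell\ge\Lambda$ is at most $\Lambda^{-1/5}$. ∎

## 5. Sard estimates and the choice of radii

Let $\mathbb B$ be the closed unit ball of $\mathbb R^d$.

**Lemma 7.** *There is an absolute integer $c_0\ge1$ such that the following hold for real polynomials of degree at most $\mathsf D\ge2$, with $\mathcal C=\mathsf D^{(d+2)^{c_0}}$.*

*(i) The set $\{F(x):x\in\mathbb B,\ |\nabla F(x)|\le\eta\}$ is a union of at most $\mathcal C$ intervals or points, of total length at most $\mathcal C\eta$.*

*(ii) Let $I'$ be an interval of length at most one, let $|G|\le1$ on $I'\times\mathbb B$, and let $0<\eta<1$. Let $n(s)$ be the number of squares of the $\eta$-grid that meet*
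$$\Sigma_s=\{(\varepsilon,G(\varepsilon,x)):\varepsilon\in I',\ x\in\mathbb B,\ |\nabla_x(F-sG)(\varepsilon,x)|\le\eta\}.$$
*Then $\int_1^2n(s)\,ds\le\mathcal C\eta^{-5/3}$.*

*Proof.* In this proof $c_0$ may increase from line to line. We use effective quantifier elimination [BPR] in the following form. Consider a formula with at most two free variables, at most two quantifier blocks, $O(d)$ variables, and $O(d)$ polynomials of degree $O(\mathsf D)$. It is equivalent to sign conditions on at most $\mathcal C$ polynomials of degree at most $\mathcal C$.

(i) This bounds the number of intervals. For $t$ in the set, let $x(t)$ be the lexicographically least point of $\mathbb B$ with $F=t$ and $|\nabla F|\le\eta$. The graph of each coordinate $x_i(t)$ is defined by a formula of the above kind, so it lies in a plane algebraic curve of degree at most $\mathcal C$. Thus $x_i$ is piecewise $C^1$ and takes almost every value at most $\mathcal C$ times. Hence $\int|x'|\,dt\le\mathcal C$. Now integrate $1=\nabla F\cdot x'\le\eta|x'|$.

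(ii) Fix $\varepsilon$ and put $\zeta=\eta^{1/3}$. Let $X_s=\{x\in\mathbb B:|\nabla(F-sG)|\le\eta\}$. By the Thom–Milnor bound, $X_s$ has at most $\mathcal C$ components. By (i), $F-sG$ oscillates by at most $\mathcal C\eta$ on each component.

For $y\in\zeta\mathbb Z\cap[-1,1]$ put
$$Z_y=\{F(x):G(x)=y,\ x\in X_s\text{ for some }s\in[1,2]\}.$$
Apply (i) to $(x,s)\mapsto F(x)-s(G(x)-y)$. It shows that $Z_y$ is covered by $\mathcal C$ intervals of length $\mathcal C\eta$.

Suppose $G$ oscillates by at least $2\zeta$ on a component of $X_s$. Then it takes two consecutive grid values $y,y+\zeta$ there, so
$$s\zeta\in Z_{y+\zeta}-Z_y+[-\mathcal C\eta,\mathcal C\eta].$$
The set of such $s$ has measure at most $\mathcal C\eta/\zeta^2=\mathcal C\zeta$. For all other $s$, $|G(X_s)|\le\mathcal C\zeta$. Integrating in $s$ and $\varepsilon$ gives $\int_1^2|\Sigma_s|\,ds\le\mathcal C\zeta$.

Finally, the boundary of $\Sigma_s$ lies in an algebraic curve of degree at most $\mathcal C$. Hence $n(s)\le\eta^{-2}|\Sigma_s|+\mathcal C/\eta$. ∎

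Given a scale $L$, choose $a,a'$ as in (A4). Let $E'$ be the span of $E_0$ and the resonant modes with $\ell\le a$, and let $P'$ be the projection onto it.

**Lemma 8.** *Outside a further subset of $I$ of measure $O(\delta^2)$, the following holds at every scale $L$. There is*
$$r=r(L,\varepsilon)\in[e^{-(\log L)^\alpha},\,2e^{-(\log L)^\alpha}]$$
*such that no real $x\in E'$ with $\|x\|_4\le R$ and no pair $k$ with $L\le\ell\le L^2$ satisfy both*
$$\big\|P'\nabla(\Phi-\tfrac12r^2M)(x)\big\|_{-4}\le r^2L^{-1/6},\qquad|\theta_k-M(x)|\le L^{-1/6}.\tag{12}$$

*Proof.* Write $r^2=2s\,e^{-2(\log L)^\alpha}$ with $s\in[1,2]$. Put $Y=2^{2(\log L)^\beta}$. Then $Y\ge\max(a',1/\delta)$ and $Y=L^{o(1)}$.

Partition $I$ into at most $Y^C$ intervals $I'$ of length at most $Y^{-4}$, on each of which the set of resonant pairs with $\ell\le Y$ is constant. There are at most $Y$ values of $a$. Fix a choice of $(I',a)$ that occurs. This fixes $E'$. By (A1) and (A2), its dimension is $d\le N+(\log L)^{21\beta}$.

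Replace $t_k$ by zero for $\ell>a'$. The remaining $t_k$, and $\nu$, extend holomorphically in $\varepsilon$ to a disc of radius $4Y^{-4}$ centred in $I'$. On this disc their moduli at most double. Lemma 4 then gives functions $\widetilde\Phi,\widetilde M$ that are bounded and holomorphic for $\varepsilon$ in the disc and $x\in E'$, $\|x\|_4<4R$. By (10) and the contraction property, for real $\varepsilon\in I'$ they differ from $\Phi,M$ by at most
$$C\delta^{-2}e^{-a'/a}\le r^{10}.$$

Take their Taylor polynomials in $(\varepsilon,x)$ of degree $\mathsf D=(\log L)^{\alpha+1}$. These approximate $\Phi,M$ and their $x$-derivatives within $r^9$ on $I'\times\{\|x\|_4\le R\}$.

Apply Lemma 7(ii) on this ball. Take $F$ to be $e^{2(\log L)^\alpha}$ times the first polynomial, $G$ the second, and $\eta=CL^{-1/6}$. By the choice of $\beta$, $\mathcal C=L^{o(1)}$. If (12) holds, then $(\varepsilon,\theta_k)$ lies within vertical distance $\eta$ of $\Sigma_s$.

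Fix one grid square meeting $\Sigma_s$. For each $\ell\in[L,L^2]$, at most $C\eta\ell$ of the lines $\varepsilon\mapsto\theta_k$ pass within $\eta$ of it. Each does so on an interval of length at most $C\eta/\ell^2$. So the square accounts for a set of $\varepsilon$ of measure at most $C\eta^2\log L$.

Summing over squares and over $(I',a)$, the set of bad $(\varepsilon,s)$ has measure at most
$$Y^C\mathcal C\,\eta^{1/3}\log L\le L^{-1/20}.$$
By Fubini's theorem, some $s$ works for every $\varepsilon$ outside a set of measure $L^{-1/20}$. Summing over scales finishes the proof. ∎

## 6. Isolation

Fix $\varepsilon$ satisfying Lemmas 3 and 8. A *cluster* is the set of resonant multiples of a primitive resonant pair. Since $\theta_{dk}=d^2\theta_k$, these multiples are consecutive, starting with $d=1$. By (6), clusters do not interlace, and time frequencies in different clusters differ by a factor of at least $1/(2\kappa)$.

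List the clusters that contain a mode in increasing order. Let $E_n$, $n\ge1$, be the span of the modes in the $n$th cluster, with projection $P_n$. Let $L_n$ be the scale such that its primitive pair has $\ell\in[L_n,2L_n)$. By (A2), the whole cluster lies in $L_n\le\ell\le L_n^2$.

Put $r_0=\delta$, $r_n=r(L_n,\varepsilon)$ and $\Gamma_n=\exp((\log L_n)^{\alpha-2})$. Since $L_n\ge2L_{n-1}$ for $n\ge2$, we have
$$r_{n-1}\ge\Gamma_n^{10}r_n\qquad(n\ge1).\tag{13}$$

Let $D_0\subset\{x\in E_0:\|x\|_4\le R-1\}$ be a compact set, to be chosen in Section 7. Define the real domains
$$D_n=D_0\times\prod_{i=1}^n\{x_i\in E_i:\|x_i\|_0\le r_i\}.$$
They lie in $\|x\|_4\le R$, because $\sum_{i\ge1}\|x_i\|_4\le1/L_0$.

Fix $n\ge1$ and write $L=L_n$, $r=r_n$. For $x\in D_{n-1}$, $h\in E_n$ with $\|h\|_0\le r$, and $0\le s\le1$, put
$$F_s(x,h)=\tfrac{1+s}2\Phi(x+h)+\tfrac{1-s}2\Phi(x-h).$$
Thus $F_1$ is the true functional and $F_0$ is even in $h$. On $E_0\oplus\dots\oplus E_n$, the norms $\|\cdot\|_{-4}$, $\|\cdot\|_0$ and $\|\cdot\|_4$ differ by factors of at most $L^C$.

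**Lemma 9.** *We have $F_s=\Phi(x)+\frac12\langle\Phi''(x)h,h\rangle+\mathcal R_s$, where*
$$|\mathcal R_s|+\|\nabla_x\mathcal R_s\|_0+r\|\nabla_h\mathcal R_s\|_0\le L^Cr^3.$$

*Proof.* The cubic Taylor remainder satisfies this bound. It remains to estimate the linear term $s\langle\nabla\Phi(x),h\rangle$.

Let $\ell_*$ be the time frequency of the primitive pair of the $n$th cluster, and put $\sigma=10(\log L)^\alpha/\ell_*$. If $\ell$ occurs in $E_i$ with $1\le i<n$, then $\ell_*\ge\ell/(2\kappa)$. Since $(\log t)^\alpha/t$ decreases for large $t$,
$$\sigma\ell\le20\kappa(3\log L_i)^\alpha\le\tfrac12(\log L_i)^\alpha.$$
So $e^{\sigma\ell}\le2r_i^{-1/2}$. Also $e^{\sigma N}\le2$.

Consequently $\|z\|_{4,\sigma}\le3R$ for all complex $z\in E_0\oplus\dots\oplus E_{n-1}$ with $\|z-x\|_4\le r$. By (10), $\|P_n\nabla\Phi(z)\|_0\le Cr^{10}$. By Cauchy's estimate, its derivative at $x$ is $O(r^9)$. ∎

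**Lemma 10.** *If $(1-1/L)r\le\|h\|_0\le r$, then*
$$\|\nabla_xF_s\|_0+r\|\nabla_hF_s\|_0\ge r^2L^{-1/5}.\tag{14}$$

*Proof.* Suppose not. Lemmas 9 and 6 give $\|(\Theta-M(x))h\|_0\le3rL^{-1/5}$. So some mode $k$ of $E_n$ satisfies
$$|\theta_k-M(x)|\le4L^{-1/5}.\tag{15}$$

By Lemma 6, the holomorphic function $z\mapsto\langle(\Phi''(z)-\Theta+M(z))h,h\rangle$ is bounded by $r^2L^{-1/5}$ on $\|z\|_4\le4R$. Cauchy's estimate and Lemma 9 give
$$\big\|(P_0+\dots+P_{n-1})\nabla(\Phi-\tfrac12r^2M)(x)\big\|_{-4}\le Cr^2L^{-1/5}.\tag{16}$$

We now remove the clusters above the gap in (A4). Write $x=x'+x''$ with $x'\in E'$. No cluster straddles the gap, so $x''$ belongs to the clusters of index less than $n$ that lie above $a'$. If there are none, (15) and (16) contradict Lemma 8.

Otherwise let $P''$ be the projection onto those clusters, and let $\Lambda\ge a'/2$ be their smallest scale. Then $\Lambda^{-1/5}\le\tau/4$, where $\tau=(\log L)^{-20}$. By (A3) and (15), their modes satisfy $|\theta_{k'}-M(x)|\ge\tau/2$. Lemma 6 therefore gives
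$$\|P''\Phi''(x)x''\|_0\ge\tfrac14\tau\|x''\|_0.$$
On the other hand, in $X^0$,
$$P''\Phi''(x)x''=P''\nabla\Phi(x)-P''\nabla\Phi(x')+O(\|x''\|_4^2).$$
The first term on the right is at most $L^Cr^2$ by (16). The second is at most $Ce^{-a'/a}\le r^{10}$ by (10). The last term can be absorbed, because the definition of $D_{n-1}$ gives
$$\|x''\|_4^2\le\|x''\|_8\|x''\|_0\le\Lambda^{-1}\|x''\|_0.$$
Hence $\|x''\|_4\le L^Cr^2$.

For complex $z\in E'$ with $\|z\|_4\le2R$, Taylor's formula and (10) now give
$$|\Phi(z+x'')-\Phi(z)|\le L^Cr^4,\qquad|M(z+x'')-M(z)|\le L^Cr^2.$$
By Cauchy's estimate, the same bounds hold for the $z$-derivatives at $x'$. So (15) and (16) imply (12) at $x'$. This contradicts Lemma 8. ∎

## 7. The topological induction

Let $F$ be smooth near a compact subset $D$ of a Euclidean space, and consider the flow $\dot x=-\varsigma\operatorname{grad}F$. Critical values refer to zeros of $dF$ in $D$.

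Call a compact interval $\mathcal W$ *admissible* if its endpoints are not critical values and no complete orbit in $D\cap F^{-1}(\mathcal W)$ meets $\partial D$. These orbits then form an isolated invariant set. Call $\mathcal W$ *essential* if, in addition, the Conley index of that set has nonzero reduced Čech cohomology over $\mathbb Z/2$. An essential interval contains a critical value.

We use three standard facts.

* **(C1) Continuation** [C]. If $\mathcal W$ is admissible throughout a smooth homotopy of functions and metrics, it is essential at one end exactly when it is essential at the other.
* **(C2) Subdivision** [C]. If an essential interval is cut at finitely many noncritical values, one of the pieces is essential. This follows from the exact sequence of an attractor–repeller pair.
* **(C3) Smith inequality.** Let $D$ be the product of $D'$ and a ball centred at $0$, with a product metric, and let $F(x,-h)=F(x,h)$. If $\mathcal W$ is admissible for $F$ and essential for $F(\cdot,0)$ on $D'$, then it is essential for $F$.

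For (C3), take an index pair invariant under $h\mapsto-h$ [F]. Its fixed sets form an index pair for the restricted flow. By the Smith inequality [Br, Ch. III, §7], the total mod 2 Čech cohomology rank of the fixed pair is at most that of the whole pair. See also [LM, §3].

### The index of the ground states

Let $\mathcal K^0=P_0\mathcal K$. For $v=x+y_0(x)$ we have $J'(v)v=J_0'(x)x$. Hence $J_0\ge c$ on
$$\mathcal N=\{x\ne0:J_0'(x)x=0\},$$
with equality exactly on $\mathcal K^0$. An analytic function has finitely many critical values on a compact set. We can therefore choose $D_0$ to be a compact neighbourhood of $\mathcal K^0$ containing no other critical point of $J_0$. For the negative gradient flow of $J_0$, in any metric, the maximal invariant set in $D_0$ is then $\mathcal K^0$.

Let $v\in\mathcal K$ and $x=P_0v$. Since $\mathcal G''(v)$ is bounded on $L^2$, the form $J''(v)$ is positive on the modes with $j>N$ when $N$ is large. Minimizing over those modes gives
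$$J_0''(x)[x,x]=\min_yJ''(v)[x+y,x+y]\le J''(v)[v,v]=-(q-2)\langle Av,v\rangle<0.$$
So near $\mathcal K^0$ the set $\mathcal N$ is a hypersurface transverse to the rays. The Morse lemma along rays gives coordinates $(z,s)\in\mathcal N\times\mathbb R$ near $\mathcal K^0$ in which $J_0=J_0(z)-s^2$.

Let $U$ be a small compact sublevel neighbourhood of $\mathcal K^0$ in $\mathcal N$. For a product metric and small $s_0>0$, the pair $(U\times[-s_0,s_0],\,U\times\{\pm s_0\})$ is an index pair. Its first cohomology is $\check H^0(U)\ne0$. Thus $\varsigma[c-1,c+1]$ is essential for $\varsigma J_0$ on $D_0$.

### Adding the clusters

Let $\Phi_n$ be the restriction of $\Phi$ to $E_0\oplus\dots\oplus E_n$. Use the metric
$$|x|_*^2=\sum_ir_i^{-2}\|x_i\|_0^2,\qquad\text{so that}\qquad|dF|_*^2=\sum_ir_i^2\|P_i\nabla F\|_0^2.$$
Let $\mathcal O_n$ be the set of points of $D_n$ within $|\cdot|_*$-distance $1/L_n$ of $\partial D_n$.

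**Proposition 11.** *For every $n\ge0$ for which $E_n$ is defined:*

*(a) $\|\nabla\Phi_n\|_0\ge r_n^2/L_n$ on $\mathcal O_n$.*

*(b) $\Phi_n$ has an essential interval on $D_n$ whose endpoints are at distance at least $r_n^3$ from all critical values.*

*Proof.* For $n=0$ use Lemma 5. Near $\partial D_0$ the gradient of $\Phi_0$ is at least $\varepsilon/C$, which gives (a). An isolating neighbourhood remains isolating under small perturbations, and the critical values of $\varsigma\varepsilon^{-1}\Phi_0$ tend to $c$. By (C1), the interval $\varsigma\varepsilon[c-1,c+1]$ satisfies (b).

Assume the result for $n-1$, with interval $[c_-,c_+]$. Write $L,r,\Gamma$ for $L_n,r_n,\Gamma_n$.

*Step 1: the boundary.* At a point of $\mathcal O_n$, either $\|h\|_0\ge(1-1/L)r$ or $x\in\mathcal O_{n-1}$. In the first case Lemma 10 applies. In the second, Lemma 9 and (13) give
$$\|\nabla_xF_s\|_0\ge r_{n-1}^2/L_{n-1}-L^Cr^2\ge r^2.$$
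So (14) holds on all of $\mathcal O_n$, and (a) follows. By (13), we also get $|dF_s|_*\ge\Gamma^9r^3$ on $\mathcal O_n$.

A complete orbit of $F_s$ in $D_n$ accumulates at critical points, which lie outside $\mathcal O_n$. If it meets $\partial D_n$, it travels a distance of at least $1/L$ inside $\mathcal O_n$. Along such an orbit, $F_s$ varies by at least $\Gamma^8r^3$.

*Step 2: near-critical values.* Let
$$Z=\{F_0(z):z\in D_n,\ |dF_0(z)|_*\le\Gamma r^3\},$$
and let $Z'$ be its closed $\Gamma r^3$-neighbourhood.

The Taylor polynomial of $F_0$ at $0$ of degree $(\log L)^{\alpha+1}$ approximates $F_0$ and $dF_0$ within $r^{10}$ on $D_n$. The set $D_n$ lies in a $|\cdot|_*$-ball of radius $L$, in dimension at most $N+(\log L)^{21}$. Apply Lemma 7(i) on this ball. Its constant satisfies $\log\mathcal C\le(\log L)^{22c_0}$, so $|Z'|\le\Gamma^2r^3$.

We can therefore choose $t_0<\dots<t_l$ in $[c_-,c_+]\setminus Z'$ that cut $[c_-,c_+]$ into pieces of length at most $\Gamma^3r^3<r_{n-1}^3$.

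Because $F_0$ is even in $h$, the set $Z$ contains all critical values of $\Phi_{n-1}$. So the $t_i$ are not critical values of $\Phi_{n-1}$. By (b) for $n-1$, the two end pieces contain no critical value. By (C2), some $\mathcal W=[t_i,t_{i+1}]$ is essential for $\Phi_{n-1}$.

*Step 3: symmetry and continuation.* Lemma 9 gives
$$|F_s-F_0|+|d(F_s-F_0)|_*\le\tfrac12\Gamma r^3.$$
Hence every critical value of $F_s$ lies within $\frac12\Gamma r^3$ of $Z$. It is therefore at distance at least $\frac12\Gamma r^3$ from the endpoints of $\mathcal W$.

Since $|\mathcal W|\le\Gamma^3r^3$, Step 1 shows that $\mathcal W$ is admissible for every $F_s$. By (C3) it is essential for $F_0$. By (C1) it is essential for $F_1=\Phi_n$. This proves (b). ∎

## 8. Proof of Theorem 1

In each small dyadic interval $I$, let $\mathcal E$ contain the values of $\varepsilon$ satisfying Lemmas 3 and 8, together with all values for which there is no resonant pair. Summing the exceptional measures over dyadic intervals proves assertion 1.

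If $\omega\in\Omega_\gamma$, then $|\theta_k|\ge\gamma/2$ for $\ell\ge1$, $\ell\ne j$. So there is no resonant pair once $\kappa<\gamma/2$. This proves assertion 2. When there is no resonant pair, $E=E_0$ and only the case $n=0$ of Proposition 11 is needed. That case uses only (A1).

**Existence.** Let $\varepsilon\in\mathcal E$. By Proposition 11, each $\Phi_n$ has a critical point $x^{(n)}\in D_n$. If there are finitely many clusters, the last of these is a critical point $x$ of $\Phi$. Otherwise, the bounds $\|x_i^{(n)}\|_0\le r_i$ give a subsequence converging in $X^4$ to some $x$. For each $i$ we have $P_i\nabla\Phi(x)=0$, so $x$ is again critical. Thus $u=u(x)$ solves (8).

**Limit profile and period.** We have $\|x-x_0\|_4\le1/L_0=o(\varepsilon)$, so $\nabla\Phi_0(x_0)=o(\varepsilon)$. By Lemma 5, $\nabla J_0(x_0)\to0$. Hence $\operatorname{dist}(x_0,\mathcal K^0)\to0$ and $\operatorname{dist}_{X^4}(u,\mathcal K)\to0$. By the choice of $m$, the minimal period of $u$ is $2\pi/m$ for small $\varepsilon$.

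**Smoothness.** For $a\ge N$, let $x^a$ be the part of $x$ with $\ell\le a$. A cluster containing a frequency above $a$ has $L_i\ge\sqrt a$. So $\|x-x^a\|_4\le C_sa^{-s}$ for every $s$. By (10) and the Lipschitz continuity of $u(\cdot)$,
$$\|\Pi_{\ge a^2}u\|_4\le Ce^{-a}+C_sa^{-s}.$$
Thus every time derivative of $u$ is bounded in $X^4$, uniformly in $\varepsilon$.

On modes with $j\ge2\ell$ we have $|\theta_k|\ge j^2/2$. So (8) gives
$$\|u\|_{s+2}\le C_s\big(\|u^p\|_s+\|\partial_t^{s+2}u\|_0\big).$$
By induction, $u$ is bounded in every $X^s$, uniformly in $\varepsilon$. Interpolating with the convergence in $X^4$ gives $\operatorname{dist}_{C^s}(u,\mathcal K)\to0$ for every $s$. This proves assertion 3. ∎
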